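\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\sumi}{\sideset{}{'}\sum}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
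\title[Voronoi Formula and the Quasi-Riemann Hypothesis]{The Cubic Voronoi Summation Formula and the Quasi-Riemann Hypothesis for $\GL_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field with ring of adeles $\BA$. We prove that the $L$-function of every unitary automorphic representation of $\GL_1(\BA)$, that is, of every unitary Hecke character of finite or infinite order, has no zero with $\Re(s)>\frac{11}{12}$. We follow the strategy by which OpenAI treated the finite order characters of $\BQ(\sqrt{-3})$, and carry it out for arbitrary test functions on an $S$-adic torus. As a consequence, the $L$-function of every unitary representation of the Weil group of $k$ has neither zeros nor poles in $\frac{11}{12}<\Re(s)<1$. This proves the quasi-Riemann hypothesis for all CM newforms, for dihedral Maass forms, and for all cuspidal representations of $\GL_n(\BA)$ that come from the Weil group.
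\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Zeros of standard $L$-functions}
Let $k$ be a number field, $\BA$ its ring of adeles, and $\pi$ a unitary cuspidal automorphic representation of $\GL_n(\BA)$. D. Jiang and Z. Li prove in \cite[Section 6]{JL} that the Godement-Jacquet kernel of $\pi$ and its dual satisfy
\begin{equation}\label{GJ}
H_{\pi,s}=-\CF_{\pi_\infty,\psi_\infty}(K_{\pi,1-s})
\end{equation}
exactly when $s$ is a zero of the finite part $L_f(s,\pi)$ of the standard $L$-function. The question behind such a criterion is where these points lie. The {\bf quasi-Riemann hypothesis} for $\pi$ asserts that they avoid a half-plane $\Re(s)>\theta$ with $\theta<1$.

For Hecke characters of \emph{finite order}, the situation changed in 2026. OpenAI obtained $\theta=\frac78$ for Dirichlet characters and over $\BQ(\sqrt{-3})$ in \cite{OA1}, and gave a second proof with $\theta=\frac{11}{12}$ in \cite{OA2}. B. Liu extended the method to finite order characters of all number fields (\cite{Liu}). L. Alp\"oge, with Claude, then proved the Riemann hypothesis for Dirichlet $L$-functions by another method (see \cite{RH}), and an extension to all finite order Hecke characters is claimed in \cite{ERH}.

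These results do not cover the Gr\"ossencharacters of infinite order. For those, the best general zero-free region known to us is the Vinogradov-Korobov region of M. Coleman (\cite{Col}), which contains no vertical strip to the left of $\Re(s)=1$. K. Sono reports in \cite{Son} that Rubinstein and Restrepo Borrero have claimed a half-plane for the characters of $\BQ(\sqrt{-3})$ of infinity type $\pm1$, and he explains why the other infinity types of that field should be accessible. Our main theorem treats all characters of all number fields.

\begin{thm}[Quasi-Riemann hypothesis for $\GL_1$]\label{main}
Let $k$ be any number field and $\nu$ any unitary character of $k^\times\backslash\BA^\times$. Then $L_f(s,\nu)$ has no zero with $\Re(s)>\frac{11}{12}$.
\end{thm}

The character $\nu$ need not be algebraic.

\subsection{The M\"obius theta function}
In the $\GL_1$-theory used in \cite{JL}, an $L$-function is the Mellin transform of a theta function. We estimate the theta function whose Mellin transforms are the reciprocals of Hecke $L$-functions. Assume that $k$ contains the twelfth roots of unity. Let $S$ be a finite set of places as in Section \ref{ssec-S}, $\CO$ the ring of $S$-integers, $\mu$ its M\"obius function, and $k_S=\prod_{v\in S}k_v$.

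\begin{thm}\label{theta}
For $V\in\CC_c^\infty(k_S^\times)$, $\eps>0$ and $y\in k_S^\times$,
\[
\sum_{0\ne n\in\CO}\mu(n)V(n/y)\ll_{k,S,V,\eps}|y|^{\frac{11}{12}+\eps}.
\]
\end{thm}

The strategy of the proof is that of \cite{OA2}, and we claim no credit for it. One twists the sum by sextic characters, among which the sixth powers give many copies of the trivial character. Poisson summation turns $\mu$ into a cubic Gauss sum, which is a coefficient of the cubic theta function of T. Kubota and S. Patterson (\cite{Pat,KP}). A Voronoi formula, which over $\BQ(\sqrt{-3})$ is developed by A. Dunn and M. Radziwi\l\l\ in \cite{DR}, turns the sextic twist into a quadratic one. The large sieve of D. R. Heath-Brown, in the form due to L. Goldmakher and B. Louvel (\cite{GL}), then applies. Unwanted cubes are removed by a recursion.

We prove each of these steps for all test functions on $k_S^\times$ at once. Hecke characters, Hilbert symbols and Jacobi sums then become part of the test function. In the finite order case, an angular character annihilates the constant term of the theta function (see \cite{Liu}). For general test functions that term is present, and we show that it occurs for too few twists to matter. No result of the 2026 papers cited above is assumed.

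\subsection{Applications to $\GL_n$}
Say that $\pi$ is of {\bf Weil type} if its Satake parameters outside a finite set $T$ of places are the Frobenius classes of a continuous unitary representation of the Weil group $W_k$. Examples are the CM newforms of all weights and levels, the Maass forms attached to real quadratic fields, and the cuspidal automorphic inductions of unitary Hecke characters.

\begin{thm}\label{weil}
Let $\sigma$ be a continuous finite-dimensional unitary representation of $W_k$. Then $L_f(s,\sigma)$ has no zero with $\Re(s)>\frac{11}{12}$ and no pole with $\frac{11}{12}<\Re(s)<1$. If $\pi$ is of Weil type, then the following hold.
\begin{enumerate}
\item The same is true of the partial Langlands $L$-function $L^T(s,\pi,\rho)$, for every algebraic representation $\rho$ of $\GL_n(\BC)$.
\item $L_f(s,\pi)\neq0$ for $\Re(s)>\frac{11}{12}$. In particular, for $n\ge2$, the identity \eqref{GJ} fails throughout this half-plane.
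\end{enumerate}
\end{thm}

For instance, the Hasse-Weil $L$-function of a CM elliptic curve over $\BQ$, or of an abelian variety with complex multiplication defined over $k$, has no zero with $\Re(s)>\frac{17}{12}$. We also obtain a power saving in Hecke's equidistribution theorem.

\begin{cor}\label{primes}
Let $\nu$ be a unitary Hecke character of $k$, not of the form $|\cdot|_\BA^{it}$, with analytic conductor $C(\nu)\geq2$. Then
\[
\sum_{N\mathfrak p\le x}\nu(\mathfrak p)\ll_{k,\eps}x^{\frac{11}{12}+\eps}\log C(\nu).
\]
Among the $P(x)$ prime ideals of $\BZ[i]$ of norm at most $x$, the number having a generator with argument in an interval $I\subset[0,\frac\pi2)$ is $\frac2\pi|I|P(x)+O_\eps(x^{\frac{11}{12}+\eps})$, uniformly in $I$.
\end{cor}

We do not obtain a half-plane for representations that are not of Weil type, such as those of elliptic curves without complex multiplication.

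\subsection{Organization of the paper}
Section \ref{sec-GS} recalls the facts on Gauss sums that we need and introduces the norms used throughout. Section \ref{sec-HA} contains the Poisson summation formula for the sextic family and the quadratic large sieve. In Section \ref{sec-V} we derive the cubic Voronoi formula from Eisenstein series. Section \ref{sec-M} proves Theorem \ref{theta}, and Section \ref{sec-Z} deduces the results on zeros.

\section{Gauss Sums and Test Functions}\label{sec-GS}

In Sections \ref{sec-GS}--\ref{sec-M}, the field $k$ contains the twelfth roots of unity. Thus $k$ is totally complex and $-1$ is a sixth power. We fix an embedding of these roots of unity in $\BC$.

\subsection{$S$-integers}\label{ssec-S}
Fix a non-trivial character $\psi$ of $k\backslash\BA$. Let $S$ be a finite set of places that contains the Archimedean places, the places above $6$ and the places where $\psi$ is ramified, and for which the ring $\CO$ of $S$-integers is principal. Then $\CO$ is a self-dual lattice in $k_S$. We give it covolume one and put $\wh\Phi(y)=\int_{k_S}\Phi(x)\psi(-xy)\ud x$.

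Write $|x|=\prod_{v\in S}|x_v|_v$, so that $|n|=\#(\CO/n\CO)$ for $0\neq n\in\CO$. For $X>0$, let $[X]\in k_S^\times$ have Archimedean coordinates $X^{1/[k:\BQ]}$ and all other coordinates $1$. It is a sixth power, and $|[X]|=X$. By the unit theorem there is a compact set $\CK\subset k_S^\times$ such that
\begin{equation}\label{units}
y\in\CO^\times\cdot\CK\cdot[\,|y|\,]\qquad\text{for all }y\in k_S^\times.
\end{equation}

A sum $\sum'$ runs over non-zero ideals of $\CO$, and $\sum^\flat$ over squarefree ideals, each represented by a generator. An unmarked sum runs over non-zero elements of $\CO$; we write $\sum_{h\in\CO}$ when zero is included. There are $O(X)$ ideals of norm at most $X$, and $n$ has $O(|n|^\eps)$ ideal divisors.

Let $\chi_n(a)=(a/n)_6$ be the sextic residue symbol. It depends only on the ideal $n\CO$, and it is identically $1$ if $n$ is a unit. All its powers are taken to be $0$ when $(a,n)\ne1$. Let $\Omega$ be the finite group $k_S^\times/k_S^{\times6}$. The reciprocity law reads
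\begin{equation}\label{rec}
\chi_n(a)=\langle a,n\rangle\chi_a(n),
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the product of the suitably normalized Hilbert symbols at the places in $S$. It is a bicharacter of $\Omega$, and $\langle a,a\rangle=\langle a,-1\rangle=1$.

\subsection{Gauss sums}
For $6\nmid j$, put
\[
\gamma_j(n)=|n|^{-\frac12}\sum_{a\bmod n}\chi_n^j(a)\psi(a/n).
\]
This has modulus $1$ for squarefree $n$ and vanishes otherwise. We have $\ov{\gamma_j}=\gamma_{-j}$ and
\begin{equation}\label{tm}
\gamma_j(mn)=\gamma_j(m)\gamma_j(n)\chi_m^j(n)\chi_n^j(m).
\end{equation}
Set $g=\gamma_4=\ov{\gamma_2}$. By \eqref{rec} and \eqref{tm},
\begin{equation}\label{gm}
g(en)=g(e)\langle e,n\rangle^4g(n)\ov\chi_{e^4}(n).
\end{equation}
In particular $g$ is invariant under cubes of units, so we may define
\begin{equation}\label{tau}
\tau(m)=\sumi_{b^3\mid m}|b|^{\frac12}g(m/b^3).
\end{equation}
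At most one term of this sum is non-zero.

\begin{lem}\label{mu}
There is a function $\lambda$ on $k_S^\times$ of modulus one, which is the product of a unitary character and a function on $\Omega$, such that $\mu(n)\gamma_1(n)=\lambda(n)g(n)$ for all $n\ne0$ in $\CO$.
\end{lem}

\begin{proof}
We may assume that $n$ is squarefree. For prime $n$, the Hasse-Davenport duplication formula gives
\[
\gamma_1(n)\gamma_4(n)=\ov\chi_n(4)\gamma_2(n)\gamma_3(n).
\]
Since $1+4=2+3$, this extends to squarefree $n$ by \eqref{tm}. Hence
\[
\mu(n)\gamma_1(n)=\ov\chi_n(4)\cdot\gamma_3(n)\cdot\mu(n)\gamma_2(n)^3\cdot g(n).
\]
Here $\chi_n(4)=\langle4,n\rangle$, because $4$ is a unit. By the product formula for Weil indices (\cite{W64}), the quadratic Gauss sum $\gamma_3(n)$ is a product of local indices at $S$, so it depends only on the class of $n$ in $\Omega$.

Finally, $\mu\gamma_2^3$ is a multiplicative function of the ideal $n\CO$, by \eqref{tm}. Its value at a prime $p$ is $-|p|^{-1/2}\sum_{x\bmod p}\chi_p^2(x(1-x))$. These are the values of a unitary Hecke character $\alpha$ that is unramified outside $3$. This is proved in \cite{W52} for $\BQ(\sqrt{-3})$, and it passes to $k$ by composition with the norm, by the Hasse-Davenport lifting relation. Thus $\mu(n)\gamma_2(n)^3=\prod_{v\in S}\alpha_v(n)^{-1}$.
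\end{proof}

\subsection{Test functions}
A subset of $\CC_c^\infty(k_S^\times)$ or of $\CC_c^\infty(k_S^\times\times k_S^\times)$ is {\bf bounded} if its members are supported in one compact set, are invariant under one open subgroup of the non-Archimedean part, and have uniformly bounded Archimedean derivatives of each order. For a function $a$ on $\CO\setminus\{0\}$ and a bounded set $\CB$, put
\[
\Theta(a;V,y)=|y|^{-\frac12}\sum_na(n)V(n/y),\qquad
\|a\|_{N_0,N}=\sup_{V\in\CB}\ \sup_{N_0\le|y|\le N}|\Theta(a;V,y)|,
\]
and $\|a\|_N=\|a\|_{0,N}$. The sum has $O(|y|)$ terms and $O(1)$ terms for each ideal. It is empty unless $|y|\gg1$.

\smallskip
\noindent{\bf Convention.} In every estimate, the bounded set on the left is arbitrary. The bounded set on the right, the implied constants and the constants denoted by $C$ may depend on it and on $k$, $S$, $\psi$ and the exponents, but on nothing else.
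\smallskip

With this convention, $\|\theta a\|_N\ll\|a\|_N$ if $\theta$ is $\lambda^{\pm1}$ or a function on $\Omega$ bounded by $1$. Indeed, the functions $x\mapsto\theta(xy)V(x)$ form a bounded set. Also, if $a'$ is supported on $e\CO$ and $a'(en)=a(n)$, then
\begin{equation}\label{dil}
\|a'\|_N=|e|^{-\frac12}\|a\|_{N/|e|}.
\end{equation}

Call $a$ {\bf equivariant} if for each $\upsilon\in\CO^\times$ there is a function $\theta$ on $\Omega$, bounded by $1$, with $a(\upsilon n)=\theta(n)a(n)$. The functions $\mu$, $\chi_u$, $\gamma_j$, $\tau$, their conjugates and their products are equivariant.

\begin{lem}\label{sep}
\begin{enumerate}
\item For $W$ in a bounded subset of $\CC_c^\infty(k_S^\times\times k_S^\times)$,
\[
\sum_{n_1,n_2}a(n_1)\ov{a(n_2)}W(n_1/y,n_2/y)\ll|y|\,\|a\|_{|y|}^2.
\]
\item For any family of equivariant functions $a_i$ and $N\ge1$,
\[
\sum_i\|a_i\|_{N_0,N}^2\ll\sum_X\sup_{V}\sum_i|\Theta(a_i;V,[X])|^2.
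\]
Here $V$ runs over a bounded set, and $X$ runs over the $O(\log 2N)$ integral powers of $2$ with $N_0\le X<2N$ and $X\gg1$.
\end{enumerate}
\end{lem}

\begin{proof}
Place the supports of a bounded set inside a large box in $k_S$, and regard its members as functions on the product of a real torus and a finite group. Let $e_j$ be the characters of this product. The Fourier coefficients are bounded by one rapidly decreasing positive sequence $\delta_j$. Choose $V_0\in\CC_c^\infty(k_S^\times)$ supported in the box and equal to $1$ on the supports. Then the functions $V_j=\delta_j^{1/2}e_jV_0$ form a bounded set, and each member of the original set is $\sum_jc_jV_j$ with $|c_j|\le\delta_j^{1/2}$. In two variables we get in the same way $W=\sum_{i,j}c_{ij}V_i\otimes\ov{V_j}$ with $|c_{ij}|\le(\delta_i\delta_j)^{1/2}$. This proves (1).

For (2), use \eqref{units} to write $y=\upsilon z[X]$, where $\upsilon$ is a unit, $z$ lies in a fixed compact set, and $X$ is the power of $2$ with $X/2<|y|\le X$. Substituting $\upsilon n$ for $n$ gives $\Theta(a_i;V,y)=\Theta(a_i;V',[X])$ with $V'$ in a bounded set. We expand $V'$ as above and apply the Cauchy-Schwarz inequality:
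\[
\|a_i\|^2_{N_0,N}\ll\sum_X\sum_j\delta_j^{1/2}|\Theta(a_i;V_j,[X])|^2.
\]
Now sum over $i$.
\end{proof}

\begin{lem}\label{six}
For all non-zero ideals $u$ and $e$,
\[
|e|^{-\eps}\|\mu\chi_u\|_N\ll\|\mu\chi_{ue^6}\|_N\ll|e|^\eps\|\mu\chi_u\|_N.
\]
\end{lem}

\begin{proof}
The function $\chi_{e^6}$ is the indicator of $(n,e)=1$. Hence
\[
(\mu\chi_{e^6})(n)=\sumi_{l\mid n,\ l\mid e^\infty}\mu(n/l),\qquad
\mu(n)=\sumi_{l\mid(n,e)}\mu(l)(\mu\chi_{e^6})(n/l).
\]
Multiply by $\chi_u(n)$, and use \eqref{dil} and $\sum'_{l\mid e^\infty}|l|^{-1/2}\ll|e|^\eps$.
\end{proof}

\section{Harmonic Analysis of the Sextic Family}\label{sec-HA}

\subsection{Poisson summation formula}
We write the Poisson formula for $\chi_{n_1}\ov\chi_{n_2}$ so that no coprimality condition links the two moduli.

\begin{lem}\label{PSF}
Let $\Phi$ be a Schwartz-Bruhat function on $k_S$, $x\in k_S^\times$, and $n_1,n_2\in\CO$ squarefree. With $m_i=n_i/(df)$,
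\begin{multline*}
\sum_{u\in\CO}\Phi(u/x)\chi_{n_1}(u)\ov\chi_{n_2}(u)\\
=|x|\sumi_{\substack{d,f\\ df\mid(n_1,n_2)}}\mu(f)\langle fm_2,fm_1\rangle
\frac{\gamma_1(fm_1)\ov{\gamma_1(fm_2)}}{|f^2m_1m_2|^{1/2}}
\sum_{h\in\CO}\ov\chi_{m_1}(h)\chi_{m_2}(h)\,\wh\Phi\Big(\frac{hx}{f^2m_1m_2}\Big).
\end{multline*}
\end{lem}

\begin{proof}
Let $r$ generate $(n_1,n_2)$, and write $n_i=rl_i$ and $l=l_1l_2$. The character $\xi=\chi_{l_1}\ov\chi_{l_2}$ is primitive modulo $l$. By \eqref{rec}, its normalized Gauss sum is $G=\langle l_2,l_1\rangle\gamma_1(l_1)\ov{\gamma_1(l_2)}$. Detect $(u,r)=1$ by M\"obius inversion and apply Poisson summation. The left-hand side becomes
\begin{equation}\label{PS1}
|x|\sumi_{e\mid r}\frac{\mu(e)\xi(e)G}{|e|\,|l|^{1/2}}\sum_{h\in\CO}\ov\xi(h)\,\wh\Phi\Big(\frac{hx}{el}\Big).
\end{equation}
On the right-hand side, fix $d$ and put $e=r/d$, so that $fm_i=el_i$. By \eqref{rec} and \eqref{tm},
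\[
\langle el_2,el_1\rangle\gamma_1(el_1)\ov{\gamma_1(el_2)}=\xi(e)^2G.
\]
Moreover,
\[
\sumi_{f\mid e}\mu(f)\ov\chi_{m_1}(h)\chi_{m_2}(h)=\ov\xi(h)\prod_{p\mid e}(1_{p\nmid h}-1)=\mu(e)\ov\xi(h)1_{e\mid h}.
\]
Replacing $h$ by $eh$ gives the $e$-th term of \eqref{PS1}.
\end{proof}

\begin{prp}\label{dual}
Let $a$ be equivariant, bounded by $1$, and supported on squarefree elements. Put $a_e(n)=a(en)$. For $U,N\ge1$,
\[
\sumi_{|u|\le U}\|a\chi_u\|_N^2\ll(UN)^\eps\Bigg(U+\sum_X\frac UX\sumi_{|df|\le CX}\frac1{|f|}\sumi_{|h|\le\frac{CX^2}{U|d|^2}}\big\|a_{df}\,\gamma_1\chi_f^2\ov\chi_h\big\|^2_{X/|df|}\Bigg),
\]
where $X$ runs over the powers of $2$ with $1\ll X<2N$. The same estimate holds with $\gamma_1$ and all the characters conjugated.
\end{prp}

\begin{proof}
By Lemma \ref{sep}(2), it suffices to bound $\sum'_{|u|\le U}|\Theta(a\chi_u;V,[X])|^2$. By \eqref{units} we may choose the generators $u$ so that $u/[U]$ lies in a fixed compact subset of $k_S$. Split them according to their class in $\Omega$. By \eqref{rec} we may then replace $\chi_u(n)$ by $\chi_n(u)$, after changing $V$ within a bounded set. Choose $\Phi\ge0$ with $\Phi\ge1$ on that compact subset and with $\wh\Phi$ compactly supported. It remains to estimate
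\[
\frac1X\sum_{u\in\CO}\Phi(u/[U])\Big|\sum_na(n)\chi_n(u)V(n/[X])\Big|^2.
\]
Open the square and apply Lemma \ref{PSF}. By \eqref{PS1}, the terms with $h=0$ vanish unless $n_1\CO=n_2\CO$, and they contribute $O(U)$.

Fix $d$, $f$ and $h\ne0$. Put $y=[X]/(df)$, $x_i=m_i/y$ and $z=hd^2[U]/[X]^2$. Up to constants and functions of $m$ on $\Omega$, all bounded by $1$, we have $\gamma_1(fm)\ov\chi_m(h)=(\gamma_1\chi_f^2\ov\chi_h)(m)$. So the sum over $m_1,m_2$ is $U|d|X^{-2}$ times a sum as in Lemma \ref{sep}(1), for the function $a_{df}\gamma_1\chi_f^2\ov\chi_h$ and the weight
\[
W(x_1,x_2)=\theta(x_1,x_2)V(x_1)\ov{V(x_2)}\,|x_1x_2|^{-\frac12}\,\wh\Phi\big(z/(x_1x_2)\big).
\]
Here $\theta$ is a function on $\Omega\times\Omega$ bounded by $1$. The weight vanishes unless $z$ lies in a fixed compact subset of $k_S$, and for such $z$ it lies in a bounded set. The triple $(d,f,h)$ therefore contributes
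\[
\ll\frac{U}{X|f|}\big\|a_{df}\gamma_1\chi_f^2\ov\chi_h\big\|^2_{X/|df|}.
\]
The condition on $z$ implies $|h|\le CX^2/(U|d|^2)$. By the unit theorem, each ideal has $O((\log2N)^{\#S})$ generators $h$ that satisfy it. This proves the estimate. For the last assertion, apply it to $\ov a$.
\end{proof}

\subsection{Quadratic large sieve}
Let $H,X\ge1$. Suppose that the numbers $c_n$ are supported on squarefree elements with $|n|\le X$, and on $O(1)$ generators of each ideal. Then
\begin{equation}\label{QLS}
\sumf_{|h|\le H}\Big|\sum_nc_n\chi_h^3(n)\Big|^2\ll(HX)^\eps(H+X)\sum_n|c_n|^2.
\end{equation}
This is \cite[Theorem 1.1]{GL} for the quadratic Hecke family of \cite[Section 2]{GL}. Indeed, the member of that family indexed by $n\CO$ is $h\mapsto\chi_h^3(\upsilon n)$ for some unit $\upsilon$ depending on $n$. One splits the $n$ according to the class of $\upsilon$ in the finite group $\CO^\times/\CO^{\times2}$.

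\begin{lem}\label{LS}
If $a$ is equivariant and $|a|\le|\tau|$, then for $H,N\ge1$,
\[
\sumf_{|h|\le H}\|a\chi_h^3\|_N^2\ll(HN)^\eps(H+N).
\]
\end{lem}

\begin{proof}
By Lemma \ref{sep}(2), consider $\Theta(a\chi_h^3;V,[X])$ with $X<2N$. Write the variable as $nb^3$ with $n$ squarefree. For a fixed ideal $b$ there are $O(X/|b|^3)$ coefficients, each of size $O(|b|^{1/2}X^{-1/2})$. By \eqref{QLS}, their contribution has $\ell^2$-norm $O((HN)^\eps(H+N)^{1/2}|b|^{-1})$ as a function of $h$. Now sum over $|b|^3\ll N$.
\end{proof}

\section{The Cubic Voronoi Summation Formula}\label{sec-V}

The coefficients of the cubic theta function were found by Patterson (\cite{Pat}), and over general fields by D. Kazhdan and Patterson (\cite{KP}). We derive them again, because the argument depends on which of the two cubic characters appears at each point.

\subsection{Eisenstein series}
Let $\Gamma=\SL_2(\CO)$, and put
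\[
\mathbf n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad
\mathbf t(a)=\begin{pmatrix}a&\\&a^{-1}\end{pmatrix},\qquad
\mathbf w_c=\begin{pmatrix}&-c^{-1}\\c&\end{pmatrix}.
\]
Kubota's cocycle defines a central extension $\widetilde G$ of $\SL_2(k_S)$ by the complex cube roots of unity. It comes with a section $\mathbf s$, continuous on the open Bruhat cell, with the following properties (\cite{KP}; see \cite{BB} for $S$-integers).
\begin{itemize}
\item $\mathbf s(\mathbf g)\mathbf s(\mathbf g')=\mathbf s(\mathbf g\mathbf g')$ if one of $\mathbf g,\mathbf g'$ has the form $\mathbf n(x)$ or $\mathbf t(a^3)$.
\item For $\gamma\in\Gamma$ with bottom row $(c,d)$, let $\iota(\gamma)=\chi_c^2(d)\mathbf s(\gamma)$ if $c\ne0$, and $\iota(\gamma)=\mathbf s(\gamma)$ if $c=0$. Then $\iota$ is a homomorphism.
\end{itemize}
We identify $\mathbf n(x)$, $\mathbf t(a)$ and $\mathbf w_c$ with their images under $\mathbf s$.

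Let $I(s)$ be the space of smooth functions on $\widetilde G$ with
\[
\phi(\zeta\,\mathbf n(x)\mathbf t(a^3)\mathbf g)=\zeta|a|^{6s}\phi(\mathbf g)\qquad(\zeta^3=1).
\]
The group $\widetilde G$ acts on it by right translation. For $c\in k_S^\times$, the function $\phi_c(x)=|c|^{2s}\phi(\mathbf w_c\mathbf n(x))$ depends only on the class $\eta$ of $c$ in $\Omega_3=k_S^\times/k_S^{\times3}$, and
\begin{equation}\label{L1}
\phi_\eta(x)\ll\prod_{v\in S}(1+|x_v|_v)^{-2\Re(s)}.
\end{equation}
So $\phi_\eta$ is integrable for $\Re(s)>\frac12$. Conversely, any family $(\phi_\eta)_{\eta\in\Omega_3}$ of Schwartz-Bruhat functions defines an element of $I(s)$, by extension by zero from the open cell.

Let $\Gamma_\infty=\{\mathbf n(x)\mathbf t(\upsilon^3):x\in\CO,\ \upsilon\in\CO^\times\}$. For $\Re(s)>1$, put
\[
E(\phi,\mathbf g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\phi(\iota(\gamma)\mathbf g).
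\]
If $\gamma=\left(\begin{smallmatrix}\alpha&*\\c&d\end{smallmatrix}\right)$ with $c\ne0$, then
\begin{equation}\label{bruhat}
\iota(\gamma)=\chi_c^2(d)\,\mathbf n(\alpha/c)\mathbf w_c\mathbf n(d/c).
\end{equation}
Poisson summation in $d$ gives
\begin{equation}\label{FE}
E(\phi,\mathbf n(x))=\sum_{\upsilon\in\CO^\times/\CO^{\times3}}\phi(\mathbf t(\upsilon))+\sum_{m\in\CO}\sum_{\eta\in\Omega_3}D_\eta(s,m)\wh{\phi_\eta}(m)\psi(mx),
\end{equation}
where
\[
D_\eta(s,m)=\sum_{c\in\eta}\frac{G(m,c)}{|c|^{2s}},\qquad G(m,c)=\sum_{d\bmod c}\chi_c^2(d)\psi(md/c).
\]
Here $c$ runs over the non-zero elements of $\CO$ in the class $\eta$, modulo $\CO^{\times3}$.

Let $r$ be squarefree. For $L\subset\BP^1(\CO/r\CO)$, let $E_L$ be the part of $E$ in which the bottom row of $\gamma$ reduces to a point of $L$. It is an Eisenstein series of level $r$. We use two standard facts, which hold on covering groups (\cite[IV.1]{MW}, \cite[II.1]{KP}). Let $K$ be a maximal compact subgroup of $\widetilde G$, and let the restriction of $\phi$ to $K$ be $K$-finite and independent of $s$. Then the series $E_L$ continue meromorphically in $s$. Moreover, the order of a pole of a linear combination of them is the largest order of the poles of its constant terms at the cusps. (Otherwise its leading Laurent coefficient would be a non-zero cusp form orthogonal to all cusp forms.)

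\begin{lem}\label{equi}
The series $D_\eta(s,m)$ continues meromorphically to $\Re(s)>\frac12$, with at most a simple pole at $s=\frac23$. Let $R_\eta(m)$ be the residue there. Then $R_1(0)>0$. If $r$ is squarefree and $e\mid r$, then the subseries defined by $(c,r)=e$ has residue
\[
\frac{|r/e|}{P(r)}R_\eta(m),\qquad\text{where } P(r)=\prod_{p\mid r}(|p|+1).
\]
\end{lem}

\begin{proof}
We have $G(0,c)=\#(\CO/c\CO)^\times$ if the ideal $c\CO$ is a cube, and $G(0,c)=0$ otherwise. Let $\delta_\eta$ be the number of elements of $\CO^\times/\CO^{\times3}$ in the class $\eta$. Then
\[
D_\eta(s,0)=\delta_\eta\prod_p\Big(1+(1-|p|^{-1})\sum_{j\ge1}|p|^{j(3-6s)}\Big)=\delta_\eta\frac{\zeta_k^S(6s-3)}{\zeta_k^S(6s-2)}.
\]
Thus $R_1(0)>0$. Since $\CO$ is principal, $\Gamma$ has one cusp, so $E$ has at most a simple pole at $s=\frac23$.

At $s=\frac23$ the Euler factor is $1+|p|^{-1}$, where the two summands come from $p\nmid c$ and $p\mid c$. The condition $(c,r)=e$ therefore multiplies the residue of $D_\eta(s,0)$ by $|r/e|/P(r)$. This condition defines a subset $L_e$ of $\BP^1(\CO/r\CO)$ with $|r/e|$ points, which $\mathbf n(\CO)$ permutes transitively. Hence the series $E_\ell$ with $\ell\in L_e$ all have the same constant term at $\infty$. It follows that the constant term at $\infty$ of $E_\ell-E/P(r)$ is holomorphic at $\frac23$ for every point $\ell$.

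Since $E_\ell(\phi,\iota(\gamma)\mathbf g)=E_{\ell\gamma}(\phi,\mathbf g)$, the same holds at every cusp. So $E_\ell-E/P(r)$ is holomorphic at $\frac23$, and hence so is $E_{L_e}-|r/e|E/P(r)$.

The expansion \eqref{FE} holds for $E_{L_e}$ with $c$ restricted by $(c,r)=e$, the first sum being present only if $e=r$. For fixed $m$, the functionals $\phi\mapsto\wh{\phi_\eta}(m)$ on $I(\frac23)$ are continuous and linearly independent. They remain independent on the dense subspace of $K$-finite vectors, and by \eqref{L1} they vary holomorphically in $\Re(s)>\frac12$. We can therefore solve the $m$-th Fourier coefficients of $E$ and $E_{L_e}$ for the Dirichlet series. The lemma follows.
\end{proof}

\begin{prp}\label{coef}
Define a function on $\Omega_3$ by $\rho_\eta(x)=\langle\eta,x\rangle^{-2}R_{x\eta}(1)$. Then for $m\ne0$,
\[
R_\eta(m)=|m|^{-\frac16}\tau(m)\rho_\eta(m).
\]
\end{prp}

\begin{proof}
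If $(c,b)=1$, then $G(mb^3,c)=G(m,c)$. Lemma \ref{equi}, with $r$ the radical of $b$ and $e=1$, gives $R_\eta(mb^3)=R_\eta(m)$.

For coprime $c_1,c_2$ we have $G(m,c_1c_2)=\chi_{c_1}^2(c_2)\chi_{c_2}^2(c_1)G(m,c_1)G(m,c_2)$. Suppose that $p^2$ exactly divides $m$. Then $G(m,p^3)=-|p|^2$, and $G(m,p^j)=0$ for all other $j\ge1$. So the subseries with $p\mid c$ is $-|p|^{2-6s}$ times the subseries with $p\nmid c$. Lemma \ref{equi} gives $R_\eta(m)=-|p|^{-1}R_\eta(m)$, that is, $R_\eta(m)=0$.

Finally, let $n$ be squarefree. Then $G(1,nc)=0$ unless $(c,n)=1$, and in that case
\[
G(1,nc)=G(1,n)\langle c,n\rangle^2\chi_c^4(n)G(1,c)=|n|^{\frac12}\gamma_2(n)\langle c,n\rangle^2G(n,c).
\]
Divide by $|nc|^{2s}$, sum over $c\in\eta$, and apply Lemma \ref{equi} with $r=n$ to both sides. We get
\[
R_{n\eta}(1)=|n|^{\frac12-\frac43+1}\gamma_2(n)\langle\eta,n\rangle^2R_\eta(n).
\]
Since $g=\ov{\gamma_2}$, these three relations and \eqref{tau} give the formula.
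\end{proof}

\subsection{Voronoi summation formula}
Choose an element of absolute value different from $1$ in each $k_v^\times$, $v\in S$. These elements generate a discrete cocompact subgroup $\Lambda$ of $k_S^\times$. Put
\[
\omega(z)=\prod_{v\in S}|z_v|_v^{\frac13}(1+|z_v|_v)^{-2},\qquad\text{so that}\quad\sum_{z\in\Lambda}\omega(z)(1+|z|)<\infty.
\]

\begin{thm}[Cubic Voronoi formula]\label{VSF}
Let $V$ lie in a bounded subset of $\CC_c^\infty(k_S^\times)$, and let $0\ne c\in\CO$. There are a constant $C^*\ll1$ and a function
\[
V^*(x)=\sum_{z\in\Lambda}\omega(z)V_z(x/z),
\]
with all $V_z$ in a bounded set independent of $V$ and $c$, such that for $X>0$ and $\alpha\ov\alpha\equiv1\bmod c$,
\[
\sum_m\frac{\tau(m)}{|m|^{1/2}}\psi\Big(\frac{\alpha m}c\Big)V\Big(\frac m{[X]}\Big)
=\chi_c^2(\alpha)\Bigg(\frac{C^*X^{1/3}}{|c|^{2/3}}+\sum_m\frac{\tau(m)}{|m|^{1/2}}\psi\Big(-\frac{\ov\alpha m}c\Big)V^*\Big(\frac{m[X]}{c^2}\Big)\Bigg).
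\]
\end{thm}

\begin{proof}
For $\phi\in I(\frac23)$, put
\[
C_\phi=\sum_{\eta\in\Omega_3}R_\eta(0)\wh{\phi_\eta}(0),\qquad W_\phi(x)=|x|^{\frac13}\sum_{\eta\in\Omega_3}\rho_\eta(x)\wh{\phi_\eta}(x).
\]
If $a$ is a cube, then $(\mathbf t(a)\phi)_\eta(x)=|a|^{-4/3}\phi_\eta(x/a^2)$. Hence, for such $a$,
\begin{equation}\label{act}
W_{\mathbf n(b)\mathbf t(a)\phi}(x)=\psi(bx)W_\phi(a^2x),\qquad C_{\mathbf n(b)\mathbf t(a)\phi}=|a|^{\frac23}C_\phi.
\end{equation}
By \eqref{L1}, $W_\phi(x)\ll|x|^{1/3}$. Apply this to the Archimedean derivatives of $\phi$ along $\mathbf n$ and $\mathbf t$, and use the invariance of $\phi$ under an open subgroup at the finite places. By \eqref{act}, $W_\phi$ is invariant under an open subgroup at the finite places, and
\begin{equation}\label{decay}
\partial W_\phi(x)\ll_{\partial,A}|x|^{\frac13}\prod_{v\in S}(1+|x_v|_v)^{-A}
\end{equation}
for every invariant differential operator $\partial$ and every $A$. Both statements are uniform when $\phi$ has fixed level and bounded derivatives on $K$.

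Thus
\[
\vartheta(\phi)=C_\phi+\sum_m\tau(m)|m|^{-\frac12}W_\phi(m)
\]
is a continuous functional on $I(\frac23)$. By \eqref{FE} and Proposition \ref{coef}, the residue of $E(\phi,\mathbf g)$ at $\frac23$ is $\vartheta(\mathbf g\phi)$ when $\phi$ is $K$-finite. By density, for all $\phi$,
\begin{equation}\label{inv}
\vartheta(\iota(\gamma)\phi)=\vartheta(\phi)\qquad(\gamma\in\Gamma).
\end{equation}

We claim that $R_{\eta_0}(1)\ne0$ for some $\eta_0$. Otherwise $\vartheta(\phi)=C_\phi$, and \eqref{inv} gives $C_{\mathbf w_1\phi}=C_\phi$. Since $\mathbf w_1\mathbf t(a)=\mathbf t(a^{-1})\mathbf w_1$ for every cube $a$, we get $|a|^{2/3}C_\phi=|a|^{-2/3}C_\phi$ from \eqref{act}. Then $C_\phi=0$ for all $\phi$, which contradicts $R_1(0)>0$.

Given $V$, define $\phi\in I(\frac23)$ by
\[
\wh{\phi_\eta}(x)=|x|^{-\frac13}\rho_\eta(x)^{-1}V(x)\quad\text{if $x\in k_S^\times$ and $x\eta=\eta_0$},
\]
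and $\wh{\phi_\eta}(x)=0$ otherwise. Then $W_\phi=V$ and $C_\phi=0$. As $V$ varies in a bounded set, $\phi$ has fixed level and bounded derivatives on $K$.

Put $a=[X^{-1/2}]$. The left-hand side of the formula is $\vartheta(\mathbf n(\alpha/c)\mathbf t(a)\phi)$. By \eqref{bruhat} and \eqref{inv}, this equals
\[
\chi_c^2(\alpha)\,\vartheta\big(\mathbf n(-\ov\alpha/c)\mathbf w_c^{-1}\mathbf t(a)\phi\big).
\]
Choose $c_0$ from a fixed set of representatives for $\Omega_3$ such that $c/c_0$ is a cube. Then $\mathbf w_c^{-1}\mathbf t(a)=\mathbf t(c_0/(ca))\mathbf w_{c_0}^{-1}$. Let $\phi^*=\mathbf w_{c_0}^{-1}\phi$. By \eqref{act}, the formula holds with $C^*=|c_0|^{2/3}C_{\phi^*}$ and $V^*(x)=W_{\phi^*}(c_0^2x)$.

Finally, fix $V_0\in\CC_c^\infty(k_S^\times)$ with $\sum_{z\in\Lambda}V_0(x/z)=1$. The functions $V_z(x)=\omega(z)^{-1}V_0(x)V^*(zx)$ form a bounded set by \eqref{decay}.
\end{proof}

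\subsection{Sextic twists}
The factor $\chi_c^2(\alpha)$ in Theorem \ref{VSF} turns a twist by $\ov\chi_h$ into a twist by the quadratic character $\chi_h^3$.

\begin{prp}\label{twist}
For squarefree $f$, $H\ge1$ and $1\le M_0\le M$,
\[
\sumi_{|h|\le H}\|\tau\ov\chi_{hf^4}\|_{M_0,M}^2\ll(HM|f|)^\eps|f|^3\Big(H+\frac{H^2}{M_0}+H^{\frac14}M^{\frac23}\Big).
\]
\end{prp}

\begin{proof}
Put $Z=HM|f|$ and $\xi=\ov\chi_{hf^4}$. By Lemma \ref{sep}(2), it suffices to treat $\Theta(\tau\xi;V,[X])$ for fixed $V$ and $M_0\le X<2M$.

Write $h=h_1h_2$, where $h_1$ is the product of the primes that divide $h$ exactly once and do not divide $f$. Let $r$ be the radical of $h_2f$. The ideal $h_2$ is a divisor of $f$ times a squarefull ideal, so
\begin{equation}\label{h2}
|r|\le|f|\,|h_2|^{\frac12},\qquad\sumi_{|h_2|\le H}|h_2|^{-\frac12}\ll Z^\eps.
\end{equation}
The character $\xi$ is defined modulo the squarefree element $h_1r$. Let $\xi_c$ be its component modulo a divisor $c$. Then
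\begin{equation}\label{add}
\xi(m)=\sumi_{r'\mid r}\beta_c\sum_{\substack{\alpha\bmod c\\(\alpha,c)=1}}\ov\xi_c(\alpha)\psi(\alpha m/c),\qquad c=h_1r',
\end{equation}
where $|\beta_c|\le|c|^{-1/2}$, and $\beta_c=0$ unless the conductor of $\xi$ divides $c$. To see this, work one prime at a time. For a non-principal component use its Gauss sum. For a principal component use
\[
1_{p\nmid m}=(1-|p|^{-1})-|p|^{-1}\sum_{\alpha\not\equiv0\bmod p}\psi(\alpha m/p).
\]
We insert \eqref{add} and apply Theorem \ref{VSF} to the test function $|\cdot|^{1/2}V$.

The constant term for $c$ is $O(|c|^{1/2-2/3}X^{1/3})=O(M^{1/3})$. It vanishes unless $\ov\xi_c\chi_c^2$ is principal and the conductor of $\xi$ divides $c$. These conditions force the exponent in $h$ of each prime not dividing $f$ to be $0$ or $4$ modulo $6$. In particular each such non-zero exponent is at least $4$, so there are $O(Z^\eps H^{1/4})$ such $h$. The constant terms therefore contribute $O(Z^\eps H^{1/4}M^{2/3})$.

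For the other terms, fix $h_2$ and $r'$. The component of $\ov\xi_c\chi_c^2$ modulo $h_1$ is the primitive quadratic character $\chi_{h_1}^3$. By the Chinese remainder theorem,
\[
\beta_c\sum_{\substack{\alpha\bmod c\\(\alpha,c)=1}}(\ov\xi_c\chi_c^2)(\alpha)\psi(-\ov\alpha m/c)=\beta'\chi_{h_1}^3(m)G'(m),
\]
where $\beta'$ is independent of $m$, $|\beta'|\le|r'|^{1/2}$, and
\[
G'(m)=\frac1{|r'|}\sum_{\substack{\alpha\bmod r'\\(\alpha,r')=1}}(\ov\xi_{r'}\chi_{r'}^2)(\alpha)\psi(-\ov\alpha m/r').
\]
The function $G'$ is independent of $h_1$, equivariant, and bounded by $1$. With $H_1=H/|h_2|$, the dual sum is therefore
\[
\ll|r|^{\frac12}\sum_{z\in\Lambda}\omega(z)\big\|\tau G'\chi_{h_1}^3\big\|_{|z|H_1^2|r|^2/M_0}.
\]
By Minkowski's inequality and Lemma \ref{LS}, the sum of its squares over $|h_1|\le H_1$ is
\[
\ll Z^\eps|r|\Big(H_1+\frac{H_1^2|r|^2}{M_0}\Big)\le Z^\eps\frac{|f|^3}{|h_2|^{1/2}}\Big(H+\frac{H^2}{M_0}\Big).
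\]
There are $O(Z^\eps)$ choices of $r'$. Summing over $h_2$ by \eqref{h2} completes the proof.
\end{proof}

\section{On the M\"obius Theta Function}\label{sec-M}

Define
\[
\CA(U,N)=\sumi_{|u|\le U}\|\mu\chi_u\|_N^2,\qquad
\CG(H,F,M)=\frac1F\sumf_{F\le|f|<2F}\ \sumi_{|h|\le H}\|g\ov\chi_{hf^4}\|_M^2.
\]

\begin{thm}\label{mean}
For $U,N\ge1$, we have $\CA(U,N)\ll(UN)^\eps(U+N)$.
\end{thm}

Call $\kappa\in(0,1]$ {\bf admissible} if
\begin{equation}\label{adm}
\CA(U,N)\ll(UN)^\eps N^\kappa(U+N)\qquad(U,N\ge1)
\end{equation}
for every bounded set and every $\eps>0$. The trivial bound $\|\mu\chi_u\|_N^2\ll N$ shows that $1$ is admissible. We shall improve any admissible exponent.

\subsection{Duality between $\CA$ and $\CG$}

\begin{lem}\label{AG}
For $U\ge N\ge1$,
\[
\CA(U,N)\ll U^{1+\eps}\Bigg(1+\sup_{\substack{F,M\ge1\\FM\le CN}}\frac{\CG(CFM,F,M)}{FM}\Bigg).
\]
\end{lem}

\begin{proof}
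Apply Proposition \ref{dual} with $a=\mu$. Only squarefree $df$ occur. By Lemma \ref{mu},
\[
(\mu_{df}\gamma_1\chi_f^2\ov\chi_h)(m)=\mu(df)\lambda(m)(g\ov\chi_{hf^4})(m)\sumi_{e\mid(d,m)}\mu(e).
\]
By \eqref{gm}, \eqref{dil} and the Cauchy-Schwarz inequality,
\[
\frac1{|f|}\big\|\mu_{df}\gamma_1\chi_f^2\ov\chi_h\big\|_{X/|df|}^2\ll|d|^\eps\sumi_{e\mid d}\frac1{|ef|}\big\|g\ov\chi_{h(ef)^4}\big\|^2_{X/|def|}.
\]
The ideal $ef$ is squarefree. We rename it $f$, at the cost of a divisor function.

Now restrict to dyadic ranges $D\le|d|<2D$ and $F\le|f|<2F$. The terms vanish unless $DF\ll X$, so $M=\max(1,X/(DF))$ satisfies $FM\asymp X/D\ll N$. Since $X<2U$, the range of $h$ is contained in $|h|\le CFM$. There are $O(D)$ ideals $d$. These ranges therefore contribute
\[
\ll U^\eps\,\frac{UD}X\,\CG(CFM,F,M)\ll U^{1+\eps}\,\frac{\CG(CFM,F,M)}{FM}.
\]
There are $O(\log^3 2N)$ choices of $X$, $D$ and $F$.
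\end{proof}

\begin{lem}\label{GA}
If $\kappa$ is admissible, then for $H,F,M\ge1$,
\[
\CG(H,F,M)\ll(HFM)^\eps M^\kappa(H+FM).
\]
\end{lem}

\begin{proof}
Put $Z=HFM$. For each $f$, apply the conjugate form of Proposition \ref{dual} to $a=g\ov\chi_{f^4}$. Denote the variables on its right-hand side by $d,e,u$ in place of $d,f,h$. By \eqref{gm} and Lemma \ref{mu}, the function $a_{de}\ov{\gamma_1}\,\ov\chi_e^2\chi_u$ equals
\[
\ov\lambda\,\mu\,\ov\chi_{de}^4\,\ov\chi_f^4\,\ov\chi_e^2\,\chi_u=\ov\lambda\,\mu\,\chi_{ud^2f^2e^6},
\]
up to a function on $\Omega$ bounded by $1$. By Lemma \ref{six}, its norm is $O(|e|^\eps\|\mu\chi_{ud^2f^2}\|_X)$.

The sum of $|e|^{-1}$ is $O(Z^\eps)$. The ideal $ud^2f^2$ has norm at most $CX^2F^2/H$, and each such ideal arises from $O(Z^\eps)$ triples $(u,d,f)$. Hence
\[
\CG(H,F,M)\ll Z^\eps\Big(H+\sum_X\frac H{XF}\,\CA\big(CX^2F^2/H,\,X\big)\Big),
\]
where $1\ll X<2M$. The sum $\CA(U,X)$ is empty for $U<1$. By \eqref{adm}, each summand is $O(Z^\eps M^\kappa(XF+H/F))$.
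\end{proof}

\subsection{Removal of the cubes}

\begin{lem}\label{cube}
For $M,B\ge1$ and every non-zero ideal $h$,
\[
\|g\ov\chi_h\|_M\ll M^\eps\big(\|\tau\ov\chi_h\|_{M/B^4,M}+\|g\ov\chi_h\|_{M/B}\big).
\]
\end{lem}

\begin{proof}
By \eqref{tau} and M\"obius inversion,
\begin{align}
\Theta(\tau\ov\chi_h;V,y)&=\sumi_b\frac{\chi_h^3(b)}{|b|}\,\Theta(g\ov\chi_h;V,y/b^3),\label{c1}\\
\Theta(g\ov\chi_h;V,y)&=\sumi_b\frac{\mu(b)\chi_h^3(b)}{|b|}\,\Theta(\tau\ov\chi_h;V,y/b^3).\label{c2}
\end{align}
Only $|b|^3\ll|y|$ contribute. We may assume that $M/B<|y|\le M$. In \eqref{c2}, the terms with $|b|\le B$ have $M/B^4\le|y/b^3|\le M$. For $|b|>B$ we have $|y/b^3|\le M/B$, and \eqref{c1} bounds $\Theta(\tau\ov\chi_h;V,y/b^3)$ by $O(\log(2M)\|g\ov\chi_h\|_{M/B})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Let $\kappa$ be admissible, and put $\kappa'=\kappa-\kappa^2/9$. We claim that for $F,M\ge1$ and $L=FM$,
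\begin{equation}\label{claim}
\CG(CL,F,M)\ll L^{1+\kappa'+\eps}.
\end{equation}
Put $B=L^{\kappa/9}$, so that $(L/B)^\kappa=L^{\kappa'}$. If $F\ge B$, then $M\le L/B$, and Lemma \ref{GA} gives \eqref{claim}.

If $F<B$, then $M/B^4\ge L/B^5\ge1$. By Lemma \ref{cube} and Proposition \ref{twist},
\[
\CG(CL,F,M)\ll L^\eps\Big(B^3\big(L+LB^5+L^{\frac{11}{12}}\big)+\CG(CL,F,M/B)\Big).
\]
The first term is acceptable because $B^8=L^{8\kappa/9}\le L^{\kappa'}$. The second is $O(L^{1+\kappa'+\eps})$ by Lemma \ref{GA}. This proves \eqref{claim}.

By Lemma \ref{AG}, the estimate \eqref{adm} holds with $\kappa'$ in place of $\kappa$ when $U\ge N$. For $U<N$, use $\CA(U,N)\le\CA(N,N)$. So $\kappa'$ is admissible. Starting from $\kappa=1$, the iterates of $\kappa\mapsto\kappa-\kappa^2/9$ tend to $0$. For a given $\eps$, finitely many steps give the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
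Let $N\ge1$. In $\CA(N,N)$ keep only the ideals $u=e^6$, of which there are $\gg N^{1/6}$. By Lemma \ref{six} and Theorem \ref{mean},
\[
N^{\frac16}\|\mu\|_N^2\ll N^\eps\CA(N,N)\ll N^{1+3\eps}.
\]
Hence $\|\mu\|_N\ll N^{5/12+\eps}$, after renaming $\eps$. Take $N=\max(1,|y|)$, and recall that the sum is empty unless $|y|\gg1$.
\end{proof}

\section{On the Zeros of $L$-Functions}\label{sec-Z}

\subsection{Hecke characters}

\begin{proof}[Proof of Theorem \ref{main}]
Non-vanishing for $\Re(s)\ge1$ is classical, so let $\frac{11}{12}<\Re(s_0)<1$. Let $k'$ be obtained from $k$ by adjoining the twelfth roots of unity. By class field theory,
\[
L_f(s,\nu\circ N_{k'/k})=\prod_\xi L_f(s,\nu\xi),
\]
where $\xi$ runs over the characters of $\mathrm{Gal}(k'/k)$. All factors are holomorphic at $s_0$, so we may assume that $k=k'$.

Choose $S$ as in Section \ref{ssec-S}, containing the places where $\nu$ is ramified. Let $\nu_S$ be the restriction of $\nu$ to $k_S^\times$. The value of $\nu$ on the ideal $n\CO$ is $\nu_S(n)^{-1}$. For $\Re(s)>1$, unfolding gives
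\[
\int_{k_S^\times/\CO^\times}\Big(\sum_n\mu(n)V(n/y)\Big)\nu_S(y)^{-1}|y|^{-s}\ud^\times y=\frac1{L^S(s,\nu)}\int_{k_S^\times}V(x)\nu_S(x)|x|^s\ud^\times x.
\]
The integrand on the left vanishes for small $|y|$, and the norm one subgroup of $k_S^\times/\CO^\times$ is compact. By Theorem \ref{theta}, the left-hand side is holomorphic for $\Re(s)>\frac{11}{12}$. The integral on the right is entire, and we can choose $V$ so that it is non-zero at $s_0$. Hence $L^S(s_0,\nu)\neq0$. The missing Euler factors are finite and non-zero at $s_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}]
By Theorem \ref{main} and the partial fraction expansion in \cite[Proposition 5.7]{IK},
\[
\frac{L_f'}{L_f}(s,\nu)\ll_{k,\eps}\log\big(C(\nu)(2+|s|)\big)\qquad\text{for }\tfrac{11}{12}+\eps\le\Re(s)\le2.
\]
Apply Perron's formula, truncated at height $x$, and move the contour to $\Re(s)=\frac{11}{12}+\eps$. Removing higher prime powers and summing by parts gives the first assertion.

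For the second, apply the first to the characters $(\alpha)\mapsto e^{4im\arg\alpha}$ of $\BQ(i)$ with $1\le m\le x$. Their analytic conductors are $O(m^2)$. The Erd\H os-Tur\'an inequality gives the result.
\end{proof}

\subsection{Representations of Weil type}

\begin{proof}[Proof of Theorem \ref{weil}]
By Brauer induction for Weil groups (\cite[(2.3.1)]{Tat}), we have
\[
\sigma=\sum_in_i\,\mathrm{Ind}_{W_{k_i}}^{W_k}\nu_i
\]
as virtual representations, with $n_i\in\BZ$, finite extensions $k_i/k$, and Hecke quasi-characters $\nu_i$. Write $|\nu_i|=|\cdot|^{t_i}$ with $t_i$ real. The $i$-th induced representation is a unitary representation twisted by $|\cdot|^{t_i}$, so terms with different $t_i$ have no constituent in common. Since $\sigma$ is unitary, we may discard the terms with $t_i\ne0$.

Thus $L_f(s,\sigma)=\prod_iL_f(s,\nu_i)^{n_i}$ with all $\nu_i$ unitary. By Theorem \ref{main}, every factor is holomorphic and non-zero for $\Re(s)>\frac{11}{12}$ with $\Re(s)\ne1$. At $s=1+it$, Frobenius reciprocity shows that the order of the product is minus the multiplicity of $|\cdot|^{-it}$ in $\sigma$. So there is no zero on that line either.

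If $\pi$ corresponds to $\sigma$, then $L^T(s,\pi,\rho)=L^T(s,\rho\circ\sigma)$. The representation $\rho\circ\sigma$ is unitarizable, and its Euler factors have no zeros or poles with $\Re(s)>0$. This proves (1). The local factors of $\pi$ never vanish, so the standard representation $\rho$ gives $L_f(s,\pi)\ne0$ for $\Re(s)>\frac{11}{12}$. The assertion about \eqref{GJ} then follows from \cite[Section 6]{JL}.
\end{proof}

\end{document}
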